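\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
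\newcommand{\cV}{\mathcal{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\del}{\partial}
\newcommand{\Ua}{\mathrm{U}}
\newcommand{\Sa}{\mathrm{S}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Dx}{\mathrm{Dx}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PSpec}{P.Spec}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}

\title[The prime spectrum of the enveloping algebra of the Witt algebra]{The topology of the prime spectrum of the enveloping algebra of the Witt algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B35, 17B66, 17B08, 16D60, 30F30}
\keywords{Witt algebra, orbit method, Dixmier map, Jacobson topology, quadratic differential}

\begin{document}

\begin{abstract}
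Let $\g$ be the Witt algebra $W=\CC[t,t^{-1}]\del$ or one of its subalgebras $W_{\geq k}$. We determine the prime spectrum of $\Ua(\g)$ as a topological space. The Dixmier map, defined on the Poisson prime spectrum of $\Sa(\g)$, is continuous, and it is closed apart from one exception at the augmentation ideal. It identifies $\Spec\Ua(\g)$ with the quotient of the Poisson spectrum in which the tensor density parameters $0$ and $1$ are glued together. This is the counterpart of Mathieu's bicontinuity theorem for solvable Lie algebras, and it extends to the Virasoro algebra.

For $W$ and $W_{\geq -1}$ we also find all inclusions between primitive ideals, and all inclusions between Poisson primitive ideals. They are given by an explicit numerical rule, which describes how the poles of a quadratic differential can collide.
\end{abstract}

\maketitle

\section{Introduction}

The orbit method predicts that the primitive ideals of an enveloping algebra are governed by coadjoint orbits. Its most complete form concerns a finite-dimensional solvable Lie algebra $\mathfrak s$. There the Dixmier map is a continuous bijection from the space of coadjoint orbits to $\Prim\Ua(\mathfrak s)$ \cite[Chapter 6]{Dix}, and Mathieu proved that it is a homeomorphism \cite{Mat}. The topology records which primitive ideals contain which, and how they vary in families. If orbits are replaced by Poisson primitive ideals, as in \cite{Goo}, the statement makes sense for Lie algebras with no adjoint group.

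The basic examples are the Witt algebra $W=\CC[t,t^{-1}]\del$, its subalgebras $W_{\geq k}=t^{k+1}\CC[t]\del$ for $k\geq -1$, and the Virasoro algebra $\Vir$. The ring $\Ua(W)$ is not Noetherian \cite{SW}, but its proper quotients have finite Gelfand--Kirillov dimension \cite{IS}. Petukhov and Sierra \cite{PS} classified the Poisson primes of $\Sa(W)$ in terms of functionals supported at finitely many points. Pham \cite{Pha25}, see also Ushirobira \cite{Ush}, attached primitive ideals to these functionals and so obtained a Dixmier map. In \cite{Pha26}, Pham described the part of $\Spec\Ua(W_{\geq -1})$ that comes from functionals supported at a single point, together with its topology. The general case was left open.

\begin{question}[{\cite[Section 8]{Pha25}, \cite[Section 5.2]{Pha26}}]\label{question}
Is the Dixmier map for the Witt algebra continuous? Is it open, or injective? Does it respect inclusions for functionals supported at several points?
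\end{question}

We answer these questions and determine the topology of the whole prime spectrum. Our setting is as follows. Let $C\subseteq\CC$ be the complement of a finite set, let $A=\cO(C)$, and let $\w=A\del$. Fix a monic polynomial $h$ with roots in $C$, and put
\[
\g=h\w .
\]
This covers $W$ and every $W_{\geq k}$, including the positive Witt algebra. A functional $\xi\in\g^*$ is \emph{local} if it is a finite sum of nonzero components
\[
\xi_x\colon f\del\longmapsto \alpha_0f(x)+\dots+\alpha_of^{(o)}(x),\qquad \alpha_o\neq0,
\]
at distinct points $x\in C$. These points form $\supp\xi$, and $o=o_x$ is the \emph{order} of $\xi_x$. We write $\delta_x(f\del)=f(x)$ and $\delta'_x(f\del)=f'(x)$. A component is \emph{exceptional} if $h(x)\neq0$ and $\xi_x=\alpha\delta_x+\lambda\delta'_x$ with $\lambda\in\{0,1\}$. A \emph{flip} of $\xi$ is obtained by replacing some exceptional components, possibly none, with other exceptional components at the same points.

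For $\xi\in\g^*$, let $P(\xi)$ be the largest Poisson ideal of $\Sa(\g)$ that vanishes at $\xi$. If $\xi$ is local, let $p=p_\xi$ be the monic polynomial of least degree such that $\xi$ restricts to a character of $p\g$, and set
\[
Q_\xi=\Ann_{\Ua(\g)}\bigl(\CC_\xi\otimes_{\Ua(p\g)}\Ua(\g)\bigr).
\]
Set $Q_\xi=0$ if $\xi$ is not local. The induction is untwisted, as in \cite{Pha26}; other conventions are discussed in Remark \ref{rem:twist}. For $P$ in the space $\PSpec\Sa(\g)$ of prime Poisson ideals, we define
\begin{equation}\label{eq:Dx}
\Dx(P)=\bigcap\{Q_\xi\mid P\text{ vanishes at }\xi\}.
\end{equation}

\begin{theorem}\label{thm:main}
The map $\Dx\colon\PSpec\Sa(\g)\to\Spec\Ua(\g)$ is a continuous surjection with finite fibres, and the Jacobson topology on $\Spec\Ua(\g)$ is the quotient topology. Moreover:
\begin{enumerate}
\item The image of a closed set $X$ is closed, unless $h=1$ and $X$ contains $P(\delta'_x)$ but not the augmentation ideal. In that case the closure of $\Dx(X)$ has one more point, the augmentation ideal.
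\item We have $\Dx(P(\xi))=Q_\xi$. A nonzero $P$ is Poisson primitive if and only if $\Dx(P)$ is primitive.
\item For local $\xi$ and $\eta$, we have $Q_\xi=Q_\eta$ if and only if $P(\xi)=P(\eta')$ for some flip $\eta'$ of $\eta$.
\end{enumerate}
\end{theorem}

The tensor density modules of weights $0$ and $1$ are known to have the same annihilator \cite{CM}. Theorem \ref{thm:main} says that this coincidence accounts for the entire difference between the two spectra. The map is not open, and this is first visible with two points (Remark \ref{rem:open}). Theorem \ref{thm:closed} describes all closed subsets of both spaces in terms of finite-dimensional varieties. Together with the simplicity theorem of Pham and Tan \cite{PTan}, we obtain the following.

\begin{corollary}\label{cor:vir}
The Dixmier map makes $\Spec\Ua(\Vir)$ a topological quotient of $\PSpec\Sa(\Vir)$, with no identifications other than those for $W$.
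\end{corollary}

Our second main result is an explicit description of the inclusion order when $h=1$. Previously this was known for one-point functions, by \cite[Corollary 4.2.9]{PS} on the Poisson side and by \cite[Section 5.2]{Pha26} for $\Ua(W_{\geq-1})$. For a local function $\xi$ and a nonempty set $S\subseteq\supp\xi$, put
\begin{equation}\label{eq:kappa}
m_x=\Bigl\lfloor\frac{o_x}{2}\Bigr\rfloor+1,\qquad
d_x=\begin{cases}o_x+1& o_x\neq1,\\ 1& o_x=1,\end{cases}\qquad
\kappa(S)=\min\Bigl\{\sum_{x\in S}d_x,\ \ 2\sum_{x\in S}m_x-2\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:order}
Let $h=1$, for instance $\g=W$ or $W_{\geq-1}$, and let $\xi,\eta$ be nonzero local functions. Then $Q_\xi\subseteq Q_\eta$ if and only if there is a surjection $\phi\colon\supp\xi\to\supp\eta$ such that each $y\in\supp\eta$ satisfies one of the following:
\begin{enumerate}
\item[(a)] the order of $\eta_y$ is less than $\kappa(\phi^{-1}(y))$;
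\item[(b)] $\phi^{-1}(y)$ is a single point $x$, and $Q_{\xi_x}=Q_{\eta_y}$.
\end{enumerate}
The same criterion characterizes $P(\xi)\subseteq P(\eta)$ if the equality in \textup{(b)} is replaced by $P(\xi_x)=P(\eta_y)$.
\end{theorem}

The equalities in (b) are decided by Lemma \ref{lem:types} and Theorem \ref{thm:main}(3). As an example, take the annihilator of a tensor product of $r\geq2$ tensor density modules, of any weights. It lies in $Q_\eta$, for a one-point function $\eta$, exactly when $\eta$ has order less than $r$. Comparing dimensions of orbits would allow all orders up to $2r-3$.

Let us describe the method. Tensor products of the orbit homomorphisms of \cite{Pha25} fix the number of points and bound the order at each, whereas the topology depends on what happens when points collide. We therefore construct orbit homomorphisms over the space of all monic polynomials of a given degree. In each family of interest we find a left ideal of the target inside the image of $\Ua(\g)$, and we control the primes containing it. The same argument applies to $\Sa(\g)$, which lets us compare the two topologies. The set-theoretic statements that $\Dx$ is onto and that all primes are completely prime, conjectured in \cite[Conjectures 8.6 and 8.7]{Pha25}, are obtained on the way.

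Several ingredients come from earlier work. The use of a large ideal in the image, followed by induction, is the strategy of \cite{PTim,Pha26} for one point. The elements that produce this ideal combine the differentiators of \cite{BF,PTim} with powers of a discriminant. For tensor densities this device is due to Feigin, Kanel-Belov and Khoroshkin \cite[Proposition 4.4]{FKK}, and Petukhov \cite{Pet} used it to show that nonzero ideals of $\Ua(W)$ contain discriminant ideals. Theorem \ref{thm:order} relies on an existence theorem of Gendron and Tahar \cite{GT} for quadratic differentials with vanishing residues.

The paper is organized as follows. Section \ref{sec:prelim} introduces the parameter spaces and the orbit homomorphisms over them, and Section \ref{sec:large} constructs the large ideals. Section \ref{sec:spec} describes the closed subsets of the two spectra. We prove Theorem \ref{thm:main} and Corollary \ref{cor:vir} in Section \ref{sec:top}, and Theorem \ref{thm:order} in Section \ref{sec:order}.

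\section{Preliminaries}\label{sec:prelim}

We work over $\CC$, and $\g=h\w$ is as in the introduction. We write $\w_{x,m}=(t-x)^m\w$. The letter $\cU$ denotes either $\Ua(\g)$ (the \emph{quantum case}) or $\Sa(\g)$ (the \emph{Poisson case}). In the Poisson case, ``ideal'' means Poisson ideal, ``left ideal'' and ``right ideal'' mean ordinary ideal, ``prime'' means prime Poisson ideal, and ``primitive'' means Poisson primitive. In both cases the ideals of $\cU$ are the right ideals that are stable under the adjoint action of $\g$.

\subsection{The varieties of inducing data}

Let $\cP_n$ be the affine variety of monic polynomials of degree $n$ with roots in $C$. For $p\in\cP_n$ we have $[p\g,p\g]=p^2h\g$.

\begin{definition}
Let $\cE_n$ be the vector bundle over $\cP_n$ whose points are the pairs $z=(p,\chi)$ with $\chi\in(p\g/p^2h\g)^*$. The \emph{roots} of $z$ are the roots $x$ of $ph$, with their multiplicities $m_x$ in $ph$. A root is \emph{free} if $h(x)\neq0$.

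By the Chinese remainder theorem, $\chi=\sum\chi_x$ with $\chi_x\in(\w_{x,m_x}/\w_{x,2m_x})^*$. The \emph{order} $o_x$ is the largest $j\geq m_x$ with $\chi_x((t-x)^j\del)\neq0$, and $o_x=m_x-1$ if $\chi_x=0$. At a simple free root we write $\chi_x=\lambda_x\delta'_x$. We call $z$ \emph{nondegenerate} if $o_x\geq2m_x-2$ at every root of $p$.
\end{definition}

If $z$ is nondegenerate, then $m_x=\lfloor o_x/2\rfloor+1$ at every root of $p$. Put
\[
\Lambda_z=\{\xi\in\g^*\mid\xi|_{p\g}=\chi\}.
\]
A local function $\xi$ defines a nondegenerate point $z(\xi)=(p_\xi,\xi|_{p_\xi\g})$. Conversely, if $z$ is nondegenerate, then $z(\xi)=z$ for every $\xi\in\Lambda_z$ whose support contains all roots of $p$. Such $\xi$ are dense in $\Lambda_z$.

\begin{definition}
A point $(p',\chi')\in\cE_{n-1}$ is an \emph{extension} of $(p,\chi)\in\cE_n$ if $p'$ divides $p$ and $\chi'|_{p\g}=\chi$. A \emph{flip} of $z$ is obtained by changing $\lambda_x$ from $0$ to $1$, or from $1$ to $0$, at some set of simple free roots. Let $z^\flat$ be the flip that changes every $1$ to $0$ and nothing else.
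\end{definition}

The local holomorphic flow of a vector field in $\g$ fixes the roots of $h$ and transports the roots of $p$ and the functionals $\chi_x$. This defines an action of $\g$ on $\cE_n$ by vector fields, which is algebraic (see Subsection \ref{subsec:T}). We call a subset \emph{invariant} if it is a union of flow lines. A closed subset is invariant exactly when its ideal is $\g$-stable. Closures of invariant constructible sets are invariant, and so are their irreducible components. In particular, the smallest closed invariant set $\cl z$ containing $z$ is irreducible. The point $z$ lies in every dense constructible invariant subset of $\cl z$, since the closure of the complement is a smaller closed invariant set.

We stratify $\cE_n$ by three discrete data: the pair $(m_x,o_x)$ at each root of $h$, the unordered list of these pairs at the free roots, and the number of simple free roots with $\lambda_x=1$. There are finitely many strata, and they are locally closed and invariant. For an irreducible closed invariant set $Y$, let $Y^\circ$ be the dense open subset cut out by one of the strata.

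\begin{definition}
A \emph{family} is an irreducible closed invariant subset $Y$ of some $\cE_n$ such that the points of $Y^\circ$ are nondegenerate. We let $Y^\flat$ be the closure of $\{z^\flat\mid z\in Y^\circ\}$.
\end{definition}

If $z$ is nondegenerate, then $z\in\cl z^\circ$, and so $\cl z$ is a family.

\begin{lemma}\label{lem:flat}
If $Y$ is a family, then $Y^\flat$ is a family of the same dimension, and $(Y^\flat)^\flat=Y^\flat$. Only finitely many families have a given $Y^\flat$. We have $\cl z^\flat=\cl{z^\flat}$ for nondegenerate $z$, and $Y$ has the form $\cl z$ if and only if $Y^\flat$ does.
\end{lemma}

\begin{proof}
On $Y^\circ$, the map $z\mapsto z^\flat$ is a morphism with finite fibres that commutes with the flows and preserves nondegeneracy. This gives the first assertion. The flips of the points of $Y^\flat$ form a constructible set of dimension $\dim Y^\flat$, and $Y$ is a component of its closure. This gives the second.

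If $Y=\cl z$, the preimage of $\cl{z^\flat}$ in $Y^\circ$ is closed, invariant and contains $z$, so it equals $Y^\circ$. Thus $Y^\flat=\cl{z^\flat}$. Conversely, if $Y^\flat=\cl{z'}$, then $z'$ lies in the image of $Y^\circ$, say $z'=z^\flat$. Then $\dim\cl z=\dim\cl{z'}=\dim Y$, so $Y=\cl z$.
\end{proof}

\subsection{Induced modules and their annihilators}

For $z=(p,\chi)$, let $J_z$ be the right ideal of $\cU$ generated by the elements $y-\chi(y)$ with $y\in p\g$. Let $M_z=\cU/J_z$, with generator $v_z$, and let $I_z$ be the largest ideal of $\cU$ contained in $J_z$. In the quantum case $I_z=\Ann M_z$, so $I_{z(\xi)}=Q_\xi$. In the Poisson case $J_z$ is the ideal of $\Lambda_z$.

For a root $x$, let $M_x=\CC_{\chi_x}\otimes_{\Ua(\w_{x,m_x})}\Ua(\w)$, with generator $v_x$. In the Poisson case we use symmetric algebras in this formula. The coproduct gives a map of $\cU$-modules
\begin{equation}\label{eq:tensor}
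M_z\longrightarrow\bigotimes_xM_x,\qquad v_z\longmapsto\bigotimes_xv_x .
\end{equation}
It is injective, because its associated graded map is induced by the inclusion $\g/p\g\subseteq\w/ph\w=\bigoplus_x\w/\w_{x,m_x}$.

\begin{lemma}\label{lem:moves}
\begin{enumerate}
\item If $z'$ is an extension of $z$, then $J_z\subseteq J_{z'}$. If $z$ is degenerate, then $J_z$ is the intersection of these $J_{z'}$.
\item In the quantum case, $I_{z'}=I_z$ for every flip $z'$ of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inclusion is clear. Suppose that $o_x\leq2m_x-3$ at a root $x$ of $p$, so that $m_x\geq2$. For $p'=p/(t-x)$ we have $[p'\g,p'\g]\subseteq\ker\chi$. Inducing $\chi$ from $p\g$ to $p'\g$ therefore gives a polynomial ring in one variable, whose points are the extensions of $\chi$ to $p'\g$. It embeds in the product of its one-dimensional quotients. By PBW, this remains true of the modules induced further to $\g$.

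(2) It is enough to flip one root $x$. Comparing associated graded modules gives $M_z\cong M_{z''}\otimes M_x$, where $z''=(p/(t-x),\chi-\chi_x)$. The annihilator of a tensor product depends only on the annihilators of the factors. Let $D=A[\del]$ be the ring of differential operators on $C$, which is a simple domain. Then $M_x=D/(t-x)D$, where $\Ua(\w)$ acts through $\pi_\lambda(f\del)=f\del+\lambda f'$ with $\lambda=\lambda_x$. So $\Ann M_x=\ker\pi_\lambda$. Since $\del\,\pi_0(u)=\pi_1(u)\,\del$, we have $\ker\pi_0=\ker\pi_1$.
\end{proof}

The elements $b_i=t^{i-1}h\del$, for $1\leq i\leq n$, give a basis of $\g/p\g$ for every $p\in\cP_n$.

\begin{lemma}\label{lem:nondeg}
Let $\xi$ be local and let $z=z(\xi)\in\cE_n$.
\begin{enumerate}
\item The vector fields on $\cE_n$ defined by $b_1,\dots,b_n$ are linearly independent at $z$.
\item In the Poisson case, $I_z=P(\xi)$.
\end{enumerate}
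\end{lemma}

\begin{proof}
We first check that $\xi([y,p\g])\neq0$ for $y\in\g\setminus p\g$. Such a $y$ vanishes to some order $a<m_x$ at a root $x$ of $p$. Then $b=o_x+1-a\geq m_x>a$. Choose $y'\in p\g$ that vanishes to order exactly $b$ at $x$ and to high order at the other roots. The bracket $[y,y']$ vanishes to order exactly $o_x$ at $x$, so $\xi([y,y'])\neq0$.

If the flow of $y\in\g$ fixes $z$, then $y$ normalizes $p\g$ and $\chi([y,p\g])=0$. Hence $y\in p\g$, which proves (1). For (2), the coadjoint vector fields of $p\g$ are tangent to $\Lambda_z$, and by the first paragraph they span its tangent space at $\xi$. The image of $P(\xi)$ in $\cO(\Lambda_z)$ is stable under these fields and vanishes at $\xi$, so it is zero. Thus $P(\xi)\subseteq J_z$. Since $J_z$ vanishes at $\xi$, we get $I_z=P(\xi)$.
\end{proof}

\subsection{Orbit homomorphisms with colliding points}\label{subsec:T}

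The ring $R_n=\cO(\cP_n)$ consists of the symmetric regular functions of the roots $x_1,\dots,x_n$, and $f\del$ acts on it by $\sum f(x_i)\,\del/\del x_i$. Thus $\g_R=R_n\otimes\g$ is a Lie--Rinehart algebra over $R_n$. We write $R_n\#\cU$ for its enveloping algebra in the quantum case, and for its symmetric algebra over $R_n$, with the natural Poisson bracket, in the Poisson case. The element $f\otimes y$ of $\g_R$ is the product $fy$, and $R_n\#\cU=R_n\cU=\cU R_n$.

Let $\bp\in R_n[t]$ be the universal monic polynomial. The diagonal action of $f\del$ multiplies $\bp$ by the regular function $\sum_i(f(t)-f(x_i))/(t-x_i)$. Hence $\bp\g_R$ and $\bp^2h\g_R$ are $\g$-stable. They act trivially on $R_n$, so they are Lie ideals of $\g_R$, and $\bp\g_R/\bp^2h\g_R$ is abelian. We define $T_n$ to be the enveloping algebra, respectively the symmetric algebra, of $\g_R/\bp^2h\g_R$.

The $R_n$-modules $\bp\g_R/\bp^2h\g_R$ and $\g_R/\bp\g_R$ are free. By Rinehart's PBW theorem \cite[Theorem 3.1]{Rin}, $T_n$ contains the symmetric algebra of the first, which is $\cO(\cE_n)$. Moreover, $T_n$ is free over $\cO(\cE_n)$ on either side, with basis the ordered monomials in $b_1,\dots,b_n$. The adjoint action of $\g$ on $\cO(\cE_n)\subseteq T_n$ is the action by Lie derivatives, so it gives the flows considered above. If $\fa\subseteq\cO(\cE_n)$ is an \emph{invariant ideal}, meaning an ordinary ideal that is $\g$-stable, then $\fa T_n=T_n\fa$ is an ideal of $T_n$.

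\begin{definition}
For a closed invariant set $Z\subseteq\cE_n$ with ideal $\fa$, put $T_Z=T_n/\fa T_n$. The natural map $\Psi_Z\colon\cU\to T_Z$ is the \emph{orbit homomorphism} of $Z$, and $I_Z=\ker\Psi_Z$. When we need to distinguish the two cases, we write $Q_Z\subseteq\Ua(\g)$ and $P_Z\subseteq\Sa(\g)$ for $I_Z$.
\end{definition}

We filter $T_Z$ by degree in the $b_i$, so that $\gr T_Z=\cO(Z)[b_1,\dots,b_n]$. If $Z$ is irreducible, then $T_Z$ is a Noetherian domain and $I_Z$ is completely prime.

\begin{proposition}\label{prop:T}
Let $Z\subseteq\cE_n$ be closed and invariant.
\begin{enumerate}
\item For $z\in Z$ with maximal ideal $\fm_z$, we have $T_Z/\fm_zT_Z=M_z$. For any dense $\Sigma\subseteq Z$, we have $I_Z=\bigcap_{z\in\Sigma}J_z=\bigcap_{z\in\Sigma}I_z$.
\item For an ideal $I$ of $\cU$, the set $Z_n(I)=\{z\in\cE_n\mid I\subseteq J_z\}$ is closed and invariant. In particular, $I_z=I_{\cl z}$.
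\item If $Y$ is a family, then every nonzero ideal of $T_Y$ contains a nonzero invariant ideal of $\cO(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The map $\cU\to T_Z/\fm_zT_Z$ kills $J_z$ and matches the bases of ordered monomials. By freeness, an element $a\in T_Z$ is determined by its images $v_za\in M_z$ for $z\in\Sigma$.

(2) The coefficients of the elements of $\Psi_{\cE_n}(I)$ in the monomial basis generate an ideal of $\cO(\cE_n)$ with zero set $Z_n(I)$. This ideal is invariant by the Leibniz rule. Applying this to $I=I_z$ gives $I_z\subseteq I_{\cl z}$, and the reverse inclusion follows from (1).

(3) By Lemma \ref{lem:nondeg}(1), there are $a_1,\dots,a_n\in\cO(Y)$ with $\det(b_i\cdot a_j)\neq0$. Take a nonzero element of least degree in the ideal, with symbol $\sigma$. Its brackets with the $a_j$ have smaller degree, so they vanish. Hence $\sum_i(b_i\cdot a_j)\,\del\sigma/\del b_i=0$ for all $j$, and $\sigma$ has degree $0$. So the ideal meets $\cO(Y)$ nontrivially, and the intersection is invariant.
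\end{proof}

By Lemma \ref{lem:moves}(2), $Q_Y=Q_{Y^\flat}$ for every family $Y$. In the quantum case we call $Y$ \emph{normalized} if $Y=Y^\flat$. In the Poisson case we call every family normalized.

\section{Large ideals in the images of the orbit homomorphisms}\label{sec:large}

In this section we show that $\Psi_Y(\cU)$ contains a nonzero left ideal of $T_Y$ when $Y$ is normalized, and we estimate the size of that ideal. We begin with a computation in the modules $M_z$.

\subsection{Differentiators in several points}

Identify $\w^{\otimes L}$ with the ring $A^{\otimes L}$ of regular functions of $L$ variables. Then $\g^{\otimes L}$ is the ideal generated by the product of the $h(s)$ over all variables $s$. Let $\mu\colon\g^{\otimes L}\to\cU$ be multiplication.

Fix $\mathbf o=(o_1,\dots,o_r)\in\NN^r$. We use $r$ blocks of variables. The $i$th block consists of $s_i$ if $o_i=0$, and of $s_i,s_i'$ if $o_i>0$. Let $L$ be the total number of variables. Let $\Delta$ be the product of all $h(s)$ and of all differences of two variables from different blocks, each unordered pair being taken once. For an even integer $N>0$, put
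\[
F=\Delta^N\prod_{o_i>0}(s_i-s_i')^{2o_i},\qquad E_{\mathbf o,N}=\mu(FA^{\otimes L}).
\]
Each factor of $F$ generates a $\g$-stable ideal, so $E_{\mathbf o,N}$ is $\g$-stable. For $G\in A^{\otimes L}$, we write $G(x_1,\dots,x_r)$ for the value of $G$ when all variables of the $i$th block equal $x_i$.

\begin{lemma}\label{lem:eval}
Fix $n$ and $\mathbf o$. For all sufficiently large even $N$, the following hold for every $z\in\cE_l$ with $l\leq n$.
\begin{enumerate}
\item Suppose that $z$ has fewer than $r$ free roots, or that it has $r$ free roots which cannot be numbered so that $o_{x_i}\geq o_i$ for all $i$. Then $E_{\mathbf o,N}\subseteq I_z$.
\item Suppose that $z$ is nondegenerate and that its free roots are $x_1,\dots,x_r$, with $o_{x_i}=o_i$. Then
\[
v_z\,\mu(FG)=\Delta^N(x_1,\dots,x_r)\prod_{o_i>0}\omega_i\cdot\sum_\pi G(x_{\pi(1)},\dots,x_{\pi(r)})\cdot w_z .
\]
Here $\pi$ runs over the permutations preserving $\mathbf o$, and $w_z$ is obtained from $\bigotimes v_x$ by replacing $v_{x_i}$ with $v_{x_i}\del$ whenever $o_i=0$. The scalars are
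\[
\omega_i=(-1)^{o_i}\binom{2o_i}{o_i}\,\chi_{x_i}\bigl((t-x_i)^{o_i}\del\bigr)^2,
\]
except in the quantum case with $o_i=1$, where $\omega_i=-2\lambda_{x_i}(\lambda_{x_i}-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a root $x$, put $e_j=(t-x)^{j+1}\del$. Then $v_xe_j=0$ for $j\geq o_x$, and in particular for $j\geq d:=2(n+\deg h)$. Reordering so that the largest index comes first, we see that $v_xe_{j_1}\cdots e_{j_k}=0$ whenever $k\geq1$ and $j_1+\dots+j_k\geq kd$.

By \eqref{eq:tensor}, $v_z\mu(FG)$ is a sum over all assignments of the $L$ variables to roots of $z$. An assignment is a point of $C^L$, and its term is zero if $FG$ vanishes there to order at least $L(d+1)$. Take $N\geq L(d+1)$. A nonzero term then uses no root of $h$, and it sends different blocks to disjoint sets of roots. There is no such term if $z$ has fewer than $r$ free roots. If $z$ has exactly $r$ free roots, only the bijections between blocks and free roots remain.

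We now compute the contribution of one block at a free root $x$. Suppose first that the block has two variables and that $o=o_i\geq o_x$. The Taylor expansion of $(s-s')^{2o}H(s,s')$ contains only monomials $(s-x)^a(s'-x)^b$ with $a+b\geq2o$, and such a monomial contributes $v_xe_{a-1}e_{b-1}$.
\begin{itemize}
\item If $a>o_x$, this is zero.
\item If $b>o_x$, it is zero in the Poisson case and equals $(b-a)v_xe_{a+b-2}$ in the quantum case. The latter vanishes unless $o=o_x=1$ and $(a,b)=(0,2)$, when it is $2\lambda_xv_x$.
\item The only other possibility is $a=b=o=o_x$.
\end{itemize}
So the contribution is zero if $o>o_x$. If $o=o_x$ and $z$ is nondegenerate, then $e_{o-1}\in\w_{x,m_x}$, and the contribution is $\omega H(x,x)v_x$, where $\omega$ is the scalar given in the statement for the root $x$. Finally, a block with one variable at a root of order $0$ sends $H(s)$ to $H(x)v_x\del$.

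In the situation of (1) all terms vanish, so $E_{\mathbf o,N}\subseteq J_z$. As $E_{\mathbf o,N}$ is $\g$-stable, it lies in $I_z$. In (2), a bijection with $o_{\pi(i)}\geq o_i$ for all $i$ must preserve $\mathbf o$. The value of $\Delta^N$ does not depend on such a $\pi$ because $N$ is even, and the formula follows.
\end{proof}

\subsection{The large ideal}\label{subsec:large}

Let $Y\subseteq\cE_n$ be a normalized family, and write $\Psi=\Psi_Y$, $T=T_Y$ and $B=\Psi(\cU)$. Let $\mathbf o$ be the list of orders at the free roots of a point of $Y^\circ$. Take $N$ as in Lemma \ref{lem:eval}, and put
\[
E=E_{\mathbf o,N},\qquad\theta=\Psi(\mu(F)),\qquad\fc=T\,\Psi(E).
\]
Since $Y$ is normalized, no $\omega_i$ vanishes on $Y^\circ$. Thus $v_z\theta$ is a nonzero multiple of $w_z$ for every $z\in Y^\circ$.

On $Y^\circ$ we have $p=p_0p_1$, where $p_0$ is a fixed polynomial whose roots are roots of $h$, and $p_1$ has only free roots. The degree of $p_1$ is $l=\sum m_i$, where $m_i=\lfloor o_i/2\rfloor+1$. So $Y$ lies over the closed invariant subvariety $p_0\cP_l\cong\cP_l$ of $\cP_n$, and $\Psi$ extends to a surjection
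\[
\rho\colon R_l\#\cU\longrightarrow T .
\]
For $f\in R_l$, put $\tilde f=f\bigl(\prod_i(t-s_i)^{m_i}\bigr)\in A^{\otimes L}$. Lemma \ref{lem:eval}(2), applied at every point of $Y^\circ$, gives
\begin{equation}\label{eq:linear}
\Psi\bigl(\mu(FG\tilde f)\bigr)=\rho(f)\,\Psi\bigl(\mu(FG)\bigr).
\end{equation}

\begin{proposition}\label{prop:large}
\begin{enumerate}
\item The nonzero left ideal $\fc$ of $T$ is contained in $B$, and it is an ideal of $B$.
\item Let $V\subseteq\cU$ be a $\g$-stable subspace of bounded degree which lies in $I_{z'}$ for every extension $z'$ of a point of $Y^\circ$. Then $\fa\,\Psi(V)\subseteq\fc$ for some nonzero invariant ideal $\fa$ of $\cO(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $T=B\rho(R_l)$, and $\rho(R_l)\Psi(E)=\Psi(E)$ by \eqref{eq:linear}. Hence $\fc=B\Psi(E)$. This is an ideal of $B$ because $E$ is $\g$-stable.

(2) Let $k$ be the number of zero entries of $\mathbf o$. For $z\in Y^\circ$, deleting one of the $k$ free roots of order $0$ gives extensions $z^{(1)},\dots,z^{(k)}$ of $z$. Let $M_z^+$ be the intersection of the kernels of the maps $M_z\to M_{z^{(i)}}$, with $M_z^+=M_z$ if $k=0$. Consider the left $\cO(Y)$-module
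\[
\cN=\{a\in T\mid v_za\in M_z^+\text{ for all }z\in Y^\circ\}.
\]
If $u\in\cU$ lies in all the $I_{z^{(i)}}$, then $M_zu\subseteq M_z^+$, and so $T\Psi(u)\subseteq\cN$. Therefore $\Psi(V)\subseteq\cN$, and $\fc\subseteq\cN$ by Lemma \ref{lem:eval}(1).

We have $\gr M_z=\Sa(\g/p\g)$. The kernel of $\gr M_z\to\gr M_{z^{(i)}}$ is generated by a linear form $\ell_i$. These forms are linearly independent, and the symbol of $w_z$ is a nonzero multiple of $\ell_1\cdots\ell_k$. So for $a\in\cN$, the symbol of $\theta$ divides the symbol of $a$ at every point of $Y^\circ$. Divisibility amounts to the solvability of a linear system, so it also holds over the field $\CC(Y)$. Thus, if $a\neq0$, there are $0\neq g\in\cO(Y)$ and $a'\in T$ such that $ga-a'\theta\in\cN$ has smaller degree than $a$. By induction, every element of $\cN$ is carried into $T\theta\subseteq\fc$ by some nonzero element of $\cO(Y)$.

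The left $\cO(Y)$-module generated by $\Psi(V)$ has bounded degree, so it is finitely generated. Hence $\fa=\{g\in\cO(Y)\mid g\Psi(V)\subseteq\fc\}$ is nonzero. It is invariant because $V$ and $\fc$ are $\g$-stable.
\end{proof}

\section{The prime spectra of \texorpdfstring{$\Ua(\g)$}{U(g)} and \texorpdfstring{$\Sa(\g)$}{S(g)}}\label{sec:spec}

In this section we describe the points and the closed subsets of both spectra, and then identify the primitive ideals. Closed subsets will correspond to the following objects.

\begin{definition}
A \emph{system} is a sequence $\bZ=(Z_n)_{n\geq0}$ of closed invariant subsets $Z_n\subseteq\cE_n$, almost all empty, such that every extension of a point of $Z_n$ lies in $Z_{n-1}$. It is \emph{flip-stable} if each $Z_n$ contains the flips of its points. We put
\[
\cV(\bZ)=\{I_Y\mid Y\text{ is a family contained in some }Z_n\},
\]
and write $\cV_\Ua(\bZ)$ or $\cV_\Sa(\bZ)$ to specify the case.
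\end{definition}

\begin{theorem}\label{thm:closed}
\begin{enumerate}
\item The map $Y\mapsto I_Y$ is a bijection from the set of normalized families to the set of nonzero primes of $\cU$.
\item The proper closed subsets of $\PSpec\Sa(\g)$ are the sets $\cV_\Sa(\bZ)$, where $\bZ$ is a system.
\item The proper closed subsets of $\Spec\Ua(\g)$ are the sets $\cV_\Ua(\bZ)$, where $\bZ$ is a flip-stable system.
\end{enumerate}
\end{theorem}

\subsection{Primes above a system}

The next proposition is the key step. It shows that all specializations of primes arise from closure inside $\cE_n$, from extensions, and from flips.

\begin{proposition}\label{prop:above}
Let $\bZ$ be a system, assumed flip-stable in the quantum case. Then $\cV(\bZ)$ is the set of primes of $\cU$ that contain $\bigcap_nI_{Z_n}$.
\end{proposition}

\begin{proof}
Every member of $\cV(\bZ)$ contains this ideal. Conversely, let $\fq$ be a prime containing it. Then $\fq\supseteq I_Y$ for some irreducible closed invariant $Y\subseteq Z_n$. Choose $Y$ with $n$ minimal, and then with $\dim Y$ minimal. We shall prove that $\fq=I_Y$.

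By minimality, $\fq\not\supseteq I_{Z_{n-1}}$, where $Z_{-1}=\emptyset$ and $I_\emptyset=\cU$. If the points of $Y^\circ$ were degenerate, Lemma \ref{lem:moves}(1) would give $I_Y\supseteq I_{Z_{n-1}}$. So $Y$ is a family. In the quantum case we replace $Y$ by $Y^\flat\subseteq Z_n$, which has the same dimension and the same ideal. Now $Y$ is normalized. We use the notation of Subsection \ref{subsec:large} and put $\bar\fq=\Psi(\fq)$, a prime of $B$. We claim that
\begin{equation}\label{eq:min}
B\cap\fa T\not\subseteq\bar\fq\qquad\text{for every nonzero invariant ideal }\fa\subseteq\cO(Y).
\end{equation}
Indeed, let $Y'\subsetneq Y$ be the zero set of $\fa$. Since $\fa$ contains a power of its radical, $\Psi^{-1}(\fa T)$ contains a power of $I_{Y'}$. If \eqref{eq:min} failed, $\fq$ would contain the ideal of a component of $Y'$, contrary to the minimality of $\dim Y$.

Let $V$ consist of the elements of $I_{Z_{n-1}}$ of degree at most $d$, where $d$ is large enough that $V\not\subseteq\fq$. Proposition \ref{prop:large}(2) gives $\fa\neq0$ with $(B\cap\fa T)\Psi(V)\subseteq\fc$. By \eqref{eq:min} and primeness, $\fc\not\subseteq\bar\fq$.

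Suppose that $\bar\fq\neq0$. In the quantum case, $\fc\bar\fq T$ is a nonzero ideal of $T$. By Proposition \ref{prop:T}(3), it contains $\fa T$ for some nonzero invariant $\fa$. Then
\[
(B\cap\fa T)\,\fc\subseteq\fc\bar\fq T\fc=\fc\bar\fq\fc\subseteq\bar\fq,
\]
which is impossible since neither factor lies in $\bar\fq$. In the Poisson case, choose $c\in\fc\setminus\bar\fq$. Then $B[c^{-1}]=T[c^{-1}]$, and $\bar\fq[c^{-1}]\cap T$ is a nonzero Poisson ideal of $T$. It contains some $\fa T$ as before, so $B\cap\fa T\subseteq\bar\fq[c^{-1}]\cap B=\bar\fq$, contrary to \eqref{eq:min}. Hence $\bar\fq=0$ in both cases.
\end{proof}

To apply this to arbitrary ideals we need the following bound. For $\Ua(W)$, the first half of the proof is the argument of \cite[Theorem 4.5]{FKK} and \cite[Proposition 1.2]{Pet}.

\begin{proposition}\label{prop:bound}
Every nonzero ideal $I$ of $\cU$ contains a power of $I_{\cE_n}$ for some $n$.
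\end{proposition}

\begin{proof}
Let $\Delta_j=\prod_{i\leq j}h(s_i)\prod_{i<i'\leq j}(s_i-s_{i'})$. We first show that $I$ contains $\mu(\Delta_r^NA^{\otimes r})$ for some $r$ and some even $N>0$.

The symmetric tensors in $\g^{\otimes j}$ form the module $\Sa^j=\prod h(s_i)\cdot R_j$, and $\mu$ identifies $\bigoplus_j\Sa^j$ with $\cU$ as a $\g$-module. Take $\sum_{j\leq r}\mu(u_j)\in I$ with $u_j\in\Sa^j$ and $u_r\neq0$. We may assume that $r\geq1$. For distinct points $x_1,\dots,x_j$ of $C$ that are not roots of $h$, evaluation at $(x_1,\dots,x_j)$ is a vector of the right $\Ua(\g)$-module $(\w^{\otimes j})^*$. It is the image of $v_z$ under a module map, where $z=\bigl(\prod(t-x_i),-\sum\delta'_{x_i}\bigr)$. Apply the quantum case of Lemma \ref{lem:eval} with $\mathbf o=(1,\dots,1)\in\NN^r$ and $G=f(s_1,\dots,s_r)$, where $f\in R_r$. We obtain an element of $\Ua(\g)$ that kills $\Sa^j$ for $j<r$ and acts on $\Sa^r$ as multiplication by $gf$, where $0\neq g\in R_r$ does not depend on $f$.

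It follows that the invariant ideal $\{f\in R_r\mid\mu(f\Sa^r)\subseteq I\}$ is nonzero. The vector fields from $\g$ span every tangent space of the connected open set $\{\Delta_r^2\neq0\}$ in $\cP_r$. So this ideal has no zeros there, and it contains a power of $\Delta_r^2$. Next, the bracket of two adjacent tensor factors is computed by applying $\del_{s_{i+1}}-\del_{s_i}$ and setting $s_i=s_{i+1}$. It vanishes on multiples of $\Delta_r^2$, so on these multiples $\mu$ is invariant under permutations of the variables. Averaging gives $\mu(\Delta_r^NA^{\otimes r})\subseteq I$ for large even $N$.

Put $G_j=\mu(\Delta_j^NA^{\otimes j})$, with $G_0=\CC$. Let $n=N(r+\deg h)$ and $K=I_{\cE_n}$. We claim that $G_jK\subseteq G_{j+1}\cU$ for $j<r$. This gives $K^r\subseteq G_r\cU\subseteq I$.

Let $R=A^{\otimes j}$ and $q=h(t)^N\prod_{i\leq j}(t-s_i)^N\in R[t]$. Each specialization $q_0$ of $q$ divides some $p\in\cP_n$, so $K\subseteq J_{(p,0)}\subseteq(q_0\g)\cU$. Consider the algebra $R\otimes\cU$, with $R$ central. By PBW, its quotient by the right ideal generated by $q(R\otimes\g)$ is a free $R$-module, with fibres $\cU/(q_0\g)\cU$. Hence for $u\in K$ we can write $1\otimes u=\sum_i(qH_i)u_i$ with $H_i\in R\otimes\g$ and $u_i\in\cU$. For $H\in\Delta_j^NR$, this gives
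\[
\mu(H)\,u=\sum_i\mu(HqH_i)\,u_i ,
\]
where $t$ is regarded as the variable $s_{j+1}$. Since $\Delta_{j+1}^N$ divides $Hq$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:unique}
If $Y$ and $Y'$ are normalized families with $I_Y=I_{Y'}$, then $Y=Y'$.
\end{proposition}

\begin{proof}
We use the notation of Subsection \ref{subsec:large}, with primes for $Y'$, and choose $N$ large enough for both families. Since $E_{\mathbf o,N}\not\subseteq I_Y=I_{Y'}$, Lemma \ref{lem:eval}(1) shows that $\mathbf o'$ is at least as long as $\mathbf o$. By symmetry the lengths agree. The same lemma then shows that each list dominates a reordering of the other. So we may assume that $\mathbf o=\mathbf o'$, and then $l=l'$.

For $a=\sum u_jf_j\in R_l\#\cU$, with $u_j\in\cU$ and $f_j\in R_l$, put $\hat a=\sum u_j\mu(F\tilde f_j)\in\cU$. By \eqref{eq:linear}, $\Psi_Y(\hat a)=\rho(a)\theta$ and $\Psi_{Y'}(\hat a)=\rho'(a)\theta'$. The rings $T_Y$ and $T_{Y'}$ are domains, so $\ker\rho=\ker\rho'$.

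Now $\ker\rho'$ contains $(p_0'\bp)^2h\g$, where $\bp$ is the universal polynomial of degree $l$. So for $z=(p_0p_1,\chi)\in Y^\circ$ we have $(p_0'p_1)^2h\g\subseteq J_z\cap\g=\ker\chi$. If some root $x$ had larger multiplicity in $p_0$ than in $p_0'$, this would give $o_x\leq2m_x-3$, contrary to nondegeneracy. By symmetry $p_0=p_0'$. Thus $Y$ and $Y'$ lie in the same $\cE_n$, and $T_Y$ and $T_{Y'}$ are the same quotient of $T_n$. Intersecting the kernel with $\cO(\cE_n)$ gives $Y=Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Each $I_{\cE_n}$ is nonzero, by Lemma \ref{lem:eval}(1) with $\mathbf o=(0,\dots,0)$ of length $n+1$. Hence each $I_Y$ is a nonzero prime. By Proposition \ref{prop:above}, the sets listed in (2) and (3) are closed, and they do not contain the prime $0$.

Let $I\neq0$ be an ideal. By Proposition \ref{prop:bound}, there is $n_0$ such that every prime containing $I$ contains $I_{\cE_{n_0}}$. Apply Proposition \ref{prop:above} to the system $(\cE_0,\dots,\cE_{n_0},\emptyset,\dots)$. It shows that each such prime is $I_Y$ for a family $Y\subseteq\cE_n$ with $n\leq n_0$. We have $I\subseteq I_Y$ exactly when $Y\subseteq Z_n(I)$. By Proposition \ref{prop:T}(2) and Lemma \ref{lem:moves}, the sets $Z_n(I)$ with $n\leq n_0$ form a system, which is flip-stable in the quantum case. This proves (2) and (3). It also proves surjectivity in (1), because $Q_Y=Q_{Y^\flat}$. Injectivity is Proposition \ref{prop:unique}.
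\end{proof}

\subsection{Primitive ideals}

\begin{proposition}\label{prop:prim}
If $P(\xi)\neq0$, then $\xi$ is local. In both the quantum and the Poisson case, the ideal $I_Y$ of a family $Y$ is primitive if and only if $Y=\cl z$ for some $z$.
\end{proposition}

\begin{proof}
If $P(\xi)\neq0$, then some $P_{\cE_n}$ vanishes at $\xi$, by Proposition \ref{prop:bound}. For $\eta\in\Lambda_z$ with $z\in\cE_n$, the bilinear form $(f,g)\mapsto\eta(fgh\del)$ on $A$ has rank at most $2n+\deg h$. This is a closed condition, so it holds for $\xi$. The kernel of the form for $\xi$ is then a nonzero ideal of $A$, so $\xi$ is local. The Poisson case now follows from Lemma \ref{lem:nondeg}(2) and Proposition \ref{prop:unique}.

In the quantum case we may assume that $Y$ is normalized, by Lemma \ref{lem:flat}. Suppose that $Y=\cl z$, and let $M=T/T\fm_z$. By Lemma \ref{lem:nondeg}(1), there are elements of $\fm_z$ that act on symbols in $M$ as the derivations $\del/\del b_i$. So $M$ is a simple $T$-module. It is faithful by Proposition \ref{prop:T}(3), since $\fm_z$ contains no nonzero invariant ideal. Let $M'=\{w\in M\mid\fc w=0\}$, a proper $B$-submodule. For $w\notin M'$ we have $\fc w=M$, so $M/M'$ is a simple $B$-module. If $b\in B$ annihilates it, then $\fc b=0$, and so $b=0$. Thus $I_Y$ is primitive.

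Conversely, suppose that $B$ is primitive. It is a domain of finite Gelfand--Kirillov dimension, and since it contains $\fc$ it has the same division ring of fractions as $T$. The centre of this division ring embeds in the endomorphism ring of a faithful simple $B$-module; see \cite[4.1.6]{Dix} and \cite[Section 2.3]{Pha26}. That ring is $\CC$, because $B$ has countable dimension. Invariant rational functions on $Y$ are central, so $\CC(Y)^\g=\CC$.

Let $a_1,a_2,\dots$ be a basis of $\cO(Y)$. By the Wronskian criterion, for each $k$ the vectors $(u\cdot a_1,\dots,u\cdot a_k)$ with $u\in\Ua(\g)$ span $\CC(Y)^k$. So some $k\times k$ minor of these vectors is nonzero. Choose $z\in Y$ at which none of these countably many minors vanishes. Then $\fm_z$ contains no nonzero invariant ideal, and $Y=\cl z$.
\end{proof}

\section{The topology of the Dixmier map}\label{sec:top}

In this section we compare the two topologies. By Theorem \ref{thm:closed}, it remains to understand what happens when a system is enlarged by flips. A flip can create new extensions, and we must show that they were essentially present already.

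\begin{lemma}\label{lem:saturate}
Let $\bZ$ be a system, and let $Z_n'$ be the set of flips of points of $Z_n$. If $h=1$ and $Z_1$ contains a point with $\lambda_x=1$, replace $Z_0'$ by the one-point set $\cE_0$. Then $\bZ'=(Z_n')$ is a flip-stable system.
\end{lemma}

\begin{proof}
The set $Z_n'$ is constructible, invariant and flip-stable. To see that it is closed, it suffices to consider a sequence $z_k'\in Z_n'$ converging to $z'=(p,\chi')$ in the Euclidean topology. Each $z_k'$ is obtained from some $z_k\in Z_n$ by adding terms $\pm\delta'_x$ at simple free roots. After passing to a subsequence, the number of terms and their signs are constant, and the roots involved converge. Then $z_k$ converges to a point $z\in Z_n$, which differs from $z'$ by the limiting terms $\pm\delta'_x$. If $x$ is a multiple root of $ph$, then $\delta'_x$ vanishes on $p\g$. If $x$ is a simple root, then $\lambda_x$ varies continuously, and the term is a flip at $x$. So $z'$ is a flip of $z$.

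Next let $z'$ be the flip of $z=(p,\chi)\in Z_n$ at a set $S$ of roots. Let $z''$ be an extension of $z'$ with polynomial $p''=p/(t-x)$. If $x\notin S$, then $z''$ is the flip at $S$ of an extension of $z$, so it lies in $Z_{n-1}'$. If $x\in S$, then $\lambda_x=0$ for $z'$ and $\lambda_x=1$ for $z$, and $z''$ is a flip of
\[
z^-=(p'',\chi^-),\qquad\chi^-=\chi-\chi_x .
\]
If $p''h=1$, then $z''\in Z_0'$ by definition. Otherwise we show that $z^-\in Z_{n-1}$. Consider the morphism
\[
C\longrightarrow\cE_n,\qquad s\longmapsto z(s)=\bigl((t-s)p'',\ \chi^-+\delta'_s\bigr).
\]
We have $z(x)=z$. The flow of $(p''h)^2\del$ moves $x$ and fixes the data at all other roots. Hence $z(s)\in Z_n$ for $s$ near $x$, and therefore for all $s\in C$. Now take $s$ to be a root of $p''h$. Then $\delta'_s$ vanishes on $(t-s)p''\g$, so $z^-$ is an extension of $z(s)$. Thus $z^-\in Z_{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
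By Theorem \ref{thm:closed}(1), there is a surjection $\Phi\colon\PSpec\Sa(\g)\to\Spec\Ua(\g)$ with $\Phi(0)=0$ and $\Phi(P_Y)=Q_Y$. We have $Q_Y=Q_{Y'}$ exactly when $Y^\flat=Y'^\flat$, so the fibres are finite by Lemma \ref{lem:flat}. If $\bZ$ is flip-stable, a family $Y$ lies in $Z_n$ exactly when $Y^\flat$ does. Hence $\Phi^{-1}(\cV_\Ua(\bZ))=\cV_\Sa(\bZ)$, and $\Phi$ is continuous.

By Lemma \ref{lem:nondeg}(2) and Propositions \ref{prop:T}(2) and \ref{prop:prim}, $\Phi(P(\xi))=Q_\xi$ for every $\xi\in\g^*$. A continuous map preserves inclusions of primes, so $\Phi(P)\subseteq Q_\xi$ whenever $P$ vanishes at $\xi$. On the other hand, every point of $Y^\circ$ is $z(\xi)$ for some $\xi$ at which $P_Y$ vanishes. So $\Phi$ is the map $\Dx$ of \eqref{eq:Dx}. Part (2) now follows from Proposition \ref{prop:prim}.

For (3), Lemma \ref{lem:moves}(2) gives one direction. Suppose that $Q_\xi=Q_\eta$, and let $Y=\cl{z(\xi)}$. By Lemma \ref{lem:flat}, $Y^\flat=\cl{z(\eta)^\flat}$. As in the proof of that lemma, $z(\eta)^\flat=z^\flat$ for some $z\in Y^\circ$ with $\cl z=Y$. The point $z$ is a flip of $z(\eta)$, so $z=z(\eta')$ for a flip $\eta'$ of $\eta$. Then $P(\eta')=P_Y=P(\xi)$.

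For (1), we may assume that $X$ is proper, so $X=\cV_\Sa(\bZ)$. Take $\bZ'$ as in Lemma \ref{lem:saturate}. The set $\cV_\Ua(\bZ')$ is closed and contains $\Dx(X)$. Let $Y'$ be a family consisting of flips of points of $Z_n$, and let $\Sigma$ be the set of points of $Z_n$ that are flips of points of $Y'^\circ$. This set is constructible and invariant, and its points are nondegenerate. By Lemma \ref{lem:moves}(2), $Q_{Y'}=Q_{\overline\Sigma}$. Since $Q_{Y'}$ is prime, it equals $Q_Y$ for a component $Y$ of $\overline\Sigma$, and $Y$ is a family in $Z_n$.

So $\cV_\Ua(\bZ')=\Dx(X)$ unless $Z_0'$ was enlarged in Lemma \ref{lem:saturate}. That happens exactly in the exceptional case of (1), and the extra point is the augmentation ideal. It lies in the closure of $\Dx(X)$ because it contains $Q_{\delta_x}=Q_{\delta'_x}$.

Finally, let $X$ be closed and a union of fibres. If $h=1$ and $X$ contains $P(\delta'_x)$, then it contains $P(\delta_x)$, and hence the augmentation ideal. So $\Dx(X)$ is closed by (1). This shows that $\Spec\Ua(\g)$ has the quotient topology.
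\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vir}]
Let $\mathbf c$ span the centre of $\Vir$. For $a\neq0$, the ring $\Ua(\Vir)/(\mathbf c-a)$ is simple over every field of characteristic zero \cite[Theorem 1.2]{PTan}. The Poisson algebra $\Sa(\Vir)/(\mathbf c-a)$ is Poisson simple over every uncountable algebraically closed such field \cite[Corollary 3.3.5]{PS}. Applying these results over $\overline{\CC(\mathbf c)}$ shows that every nonzero ideal meets $\CC[\mathbf c]$, in both cases. So each spectrum consists of $0$, the ideals $(\mathbf c-a)$ with $a\neq0$, and the spectrum for $W$. A proper closed subset is the union of finitely many points $(\mathbf c-a)$ and a closed subset of the spectrum for $W$. The Dixmier map sends $0$ to $0$ and $(\mathbf c-a)$ to $(\mathbf c-a)$, so the corollary follows from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:open}
The Dixmier map is not open. Let $h=1$, and let $Y\subseteq\cE_2$ be the closure of the set of points with two simple roots whose parameters differ by $5$. Let $\Omega$ be the complement of $\cV_\Sa(\cE_0,\cE_1,Y,\emptyset,\dots)$. It contains $P(\delta'_x+5\delta'_y)$ for $x\neq y$. The image of this point is $Q_{\delta_x+5\delta'_y}$, which contains $Q_Y$. If $\Dx(\Omega)$ were open, it would contain $Q_Y$. But the only preimage of $Q_Y$ is $P_Y$, which is not in $\Omega$.
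\end{remark}

\begin{remark}\label{rem:twist}
Inducing left modules instead of right modules replaces $\xi$ by $-\xi$ and applies the antipode. All our results then hold with $-1$ in place of $1$. The twist by half the trace, which is customary for solvable Lie algebras and appears in \cite{Pha25}, shifts each $\lambda_x$ by $\frac12$. With that twist the map is not continuous for $h=1$. Indeed, $P(\delta_x)$ lies in the augmentation ideal. The annihilator of the half-densities does not, since the points of $\cE_1$ with $\lambda_x=\frac12$ form a flip-stable system on their own.
\end{remark}

\section{Inclusions of primitive ideals}\label{sec:order}

In this section $h=1$, and we prove Theorem \ref{thm:order}. We first translate the Poisson statement into the language of quadratic differentials. We then construct the collisions allowed by the theorem, and use Theorem \ref{thm:closed} to exclude all other inclusions.

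\subsection{Local functions as quadratic differentials}

Every local function has the form $\xi(f\del)=\sum_{x\in C}\Res_x(fq\,dt)$ for a unique rational function $q$ that vanishes at infinity and has its poles in $C$. We identify $\xi$ with $q$. The pole at $x$ has order $o_x+1$, and under the flows its polar part transforms as that of the quadratic differential $q\,dt^2$.

The \emph{type} of $\xi_x$ consists of the order $o_x$ together with, when $o_x$ is odd, the quadratic residue $(\Res_x\sqrt q\,dt)^2$. The latter equals $\lambda_x$ when $o_x=1$. The list of types is preserved by the flows and depends only on $z(\xi)$. The last assertion of the next lemma is a form of \cite[Theorems 4.2.1 and 4.3.1]{PS}.

\begin{lemma}\label{lem:types}
Let $z(\xi)\in\cE_n$. Let $\mathbb O$ be the set of local functions with the same list of types as $\xi$, and let $O=z(\mathbb O)$. Then $O$ is irreducible and locally closed of dimension $n$, and every point of $\overline O\setminus O$ is degenerate. The ideal of $\mathbb O$ in $\Sa(\g)$ is $P(\xi)$. We have $P(\eta)=P(\xi)$ if and only if $\eta\in\mathbb O$.
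\end{lemma}

\begin{proof}
At a root $x$ of multiplicity $m$, the point $z(\xi)$ records the coefficients of $(t-x)^{-2m},\dots,(t-x)^{-m-1}$ in $q$. If $o_x$ is even, the first of them is zero, which leaves $m-1$ parameters. If $o_x$ is odd, they are equivalent to the polar part $a_0(t-x)^{-m}+\dots+a_{m-1}(t-x)^{-1}$ of $\sqrt q$, up to sign. Fixing $a_{m-1}$ again leaves $m-1$ parameters. Adding the positions of the roots, we see that the locally closed invariant set $O$ is irreducible of dimension $n$.

By Lemma \ref{lem:nondeg}(1), $\dim\cl z\geq n$ for every nondegenerate $z\in\cE_n$. So $\cl z=\overline O$ for $z\in O$, and the points of $\overline O\setminus O$ are degenerate. Since $\mathbb O\cap\Lambda_z$ is dense in $\Lambda_z$ for $z\in O$, the ideal of $\mathbb O$ is $P_{\overline O}=P(\xi)$. The last assertion follows from Proposition \ref{prop:unique}.
\end{proof}

Fix a local function $\xi$. For a nonempty set $S\subseteq\supp\xi$, let $n(S)=\sum_{x\in S}m_x$. Let $\mathbb O(S)$ and $O(S)$ be the sets attached by the lemma to $\sum_{x\in S}\xi_x$, and let $\cC(S)$ be the Zariski closure of $\mathbb O(S)$ in $\g^*$. Then $P(\xi)\subseteq P(\eta)$ if and only if $\eta\in\cC(\supp\xi)$. The set $\cC(S)$ is closed under pointwise limits. Since supports can be made disjoint by a small translation, we have
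\begin{equation}\label{eq:add}
\cC(S)+\cC(S')\subseteq\cC(S\cup S')\qquad\text{when }S\cap S'=\emptyset .
\end{equation}

\subsection{Existence of collisions}

When several poles collide simultaneously, their quadratic residues usually tend to infinity. To keep the residues fixed, we let the poles approach one another in a special configuration.

\begin{lemma}\label{lem:config}
Let $k_1,k_2$ be odd integers, let $e\geq1$, and let $k_3,\dots,k_{e+2}\leq-4$ be even integers. Assume that $-4-\sum_jk_j\geq2e$. For distinct $u_1,\dots,u_{e+2}\in\CC$ and $i\geq3$, put
\[
\varphi=\prod_j(\tau-u_j)^{k_j/2},\qquad\varrho_i(u)=\Res_{u_i}\varphi\,d\tau ,
\]
using any local branches. Then there is a point $u^0$ at which the map $\varrho=(\varrho_3,\dots,\varrho_{e+2})$ vanishes and is a submersion.
\end{lemma}

\begin{proof}
We use the following case of \cite[Th\'eor\`emes 1.4, 1.5 and 1.7]{GT}. Take a list of orders with sum $-4$, consisting of two odd integers, $e$ even integers that are at most $-4$, and one even integer that is at least $2e$. Then there is a quadratic differential on $\mathbb P^1$ with exactly these singularities whose quadratic residues all vanish. Placing the zero of even order at infinity gives $u^0$ with $\varrho(u^0)=0$.

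Suppose that $\sum_{i\geq3}c_i\,d\varrho_i=0$ at $u=u^0$, and put $\ell(f)=\sum_{i\geq3}c_i\Res_{u_i}f\varphi\,d\tau$ for a rational function $f$. Differentiating with respect to $u_j$ shows that $\ell((\tau-u_j)^{-1})=0$ for all $j$. For $a\geq1$, the derivative of $(\tau-u_1)^{-a}\varphi$ has no residues. Therefore $\ell$ vanishes on
\[
\Bigl(\frac{k_1}{2}-a\Bigr)(\tau-u_1)^{-a-1}+\sum_{j\neq1}\frac{k_j}{2}(\tau-u_1)^{-a}(\tau-u_j)^{-1}.
\]
Since $k_1$ is odd, partial fractions and induction give $\ell((\tau-u_1)^{-a})=0$ for all $a\geq1$. Linear combinations of these functions have arbitrary jets at $u_3,\dots,u_{e+2}$. Hence all $c_i$ vanish.
\end{proof}

Let $\cQ_k$ be the set of local functions $G(t)/(t-y)^k$ with $y\in C$ and $\deg G<k$. It consists of $0$ and the one-point functions of order less than $k$.

\begin{proposition}\label{prop:collide}
If $n(S)\geq2$, then $\cQ_{\kappa(S)}\subseteq\cC(S)$.
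\end{proposition}

\begin{proof}
Write $n=n(S)$ and $\kappa=\kappa(S)$. Call $x\in S$ \emph{odd} if $d_x=2m_x-1$, and \emph{even} if $d_x=2m_x$. An even point has $m_x\geq2$. If there are at most two odd points, then $\kappa=2n-2$. If there are at least two, then $\kappa=\sum d_x$. We set $\lambda_x=0$ when $o_x\neq1$.

\emph{Case 1: $|S|\leq2$.} Let $D\subseteq\cE_n$ be the set of degenerate points with only one root. It is irreducible of dimension $n-1$, and $\bigcup_{z\in D}\Lambda_z=\cQ_{2n-2}$. So it suffices to show that $D\subseteq\overline O$, where $O=O(S)$.

We define a regular function $g$ on $\overline O$ with no zeros on $O$. If $|S|=2$, let $g$ be the square of the difference of the two roots. If $S=\{x\}$, let $g$ be the polar coefficient of order $o_x+1$. In both cases $g$ has a zero on $\overline O$. In the first case, translate the two polar parts to the same point. In the second, let the leading coefficient tend to $0$ in the parametrization of Lemma \ref{lem:types}, which is possible because $m_x\geq2$. The zero set of $g$ therefore has dimension $n-1$. It lies in $D$ by Lemma \ref{lem:types}, so it equals $D$.

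\emph{Case 2: $|S|\geq3$, with at most two odd points.} Let $e\geq1$ be the number of even points. Take for $k_3,\dots,k_{e+2}$ the numbers $-d_x$ at the even points. Take for $k_1,k_2$ the numbers $-d_x$ at the odd points, using the value $1$ for each that is missing. Then $\sum k_j=-\kappa=2-2n$. Since $n\geq e+|S|\geq e+3$, Lemma \ref{lem:config} applies. Let $\lambda_j$ be the value of $\lambda_x$ at the corresponding point, and $\lambda_j=0$ for a missing point.

Fix $y\in C$ and a polynomial $G$ with $\deg G<\kappa$ and $G(y)\neq0$. Consider
\[
q_{\epsilon,u}=G(t)\prod_j(t-y-\epsilon u_j)^{k_j}+\sum_j\frac{\lambda_j}{(t-y-\epsilon u_j)^2}.
\]
For small $\epsilon\neq0$ and $u$ near $u^0$, this local function has the required orders, and it has the required types at the odd points. Substituting $t=y+\epsilon\tau$ gives
\[
\epsilon^{\kappa-2}q_{\epsilon,u}\,dt^2=\Bigl(G(y+\epsilon\tau)\prod_j(\tau-u_j)^{k_j}+\epsilon^{\kappa-2}\sum_j\frac{\lambda_j}{(\tau-u_j)^2}\Bigr)d\tau^2 .
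\]
The residues of the square root of the right-hand side at the even points form a holomorphic map $\tilde\varrho(\epsilon,u)$ near $(0,u^0)$, and $\tilde\varrho(0,u)=\sqrt{G(y)}\,\varrho(u)$. Let $\mathbf r\in\CC^e$ be a vector of square roots of the prescribed quadratic residues. By the implicit function theorem, the equation $\tilde\varrho(\epsilon,u)=\epsilon^{n-2}\mathbf r$ has a solution $u(\epsilon)$ that tends to $u^0$ as $\epsilon\to0$. Then $q_{\epsilon,u(\epsilon)}\in\mathbb O(S)$, and in the limit
\[
\frac{G(t)}{(t-y)^\kappa}+\frac{\sum_j\lambda_j}{(t-y)^2}\in\cC(S).
\]
These functions are dense in $\cQ_\kappa$.

\emph{Case 3: at least three odd points.} Let $x$ be an odd point and $S'=S\setminus\{x\}$. Then $\kappa(S')=\kappa-d_x$, and $\cQ_{\kappa(S')}\subseteq\cC(S')$ by induction on $|S|$. Take $y$ and $G$ as in Case 2. For $y'\neq y$ near $y$, the function
\[
\frac{G(t)}{(t-y)^{\kappa-d_x}(t-y')^{d_x}}+\frac{\lambda_x}{(t-y')^2}
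\]
has the type of $\xi_x$ at $y'$, and its component at $y$ lies in $\cQ_{\kappa(S')}$. By \eqref{eq:add}, it belongs to $\cC(S)$. Letting $y'\to y$ gives a dense subset of $\cQ_\kappa$.
\end{proof}

\subsection{The inclusion order}

\begin{proof}[Proof of Theorem \ref{thm:order}]
We first treat Poisson ideals. The criterion is sufficient by Proposition \ref{prop:collide} and \eqref{eq:add}; note that (a) forces $n(\phi^{-1}(y))\geq2$.

For the converse, let $\mathcal S$ consist of $0$ and all $\eta$ that satisfy the Poisson criterion. Put
\[
Z_l=\{z\in\cE_l\mid\Lambda_z\subseteq\mathcal S\}\quad\text{for }l\leq n(\supp\xi),
\]
and $Z_l=\emptyset$ for larger $l$. Membership in $\mathcal S$ is a constructible condition that depends only on types, so $Z_l$ is constructible and invariant. Extensions of points of $Z_l$ lie in $Z_{l-1}$. We claim:
\begin{quote}
If $\eta^{(k)}\in\mathcal S$ converges pointwise to a local function $\eta$, and the supports stay in a compact subset of $C$, then $\eta\in\mathcal S$.
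\end{quote}
Granting this, each $Z_l$ is closed, because if $z_k\to z$ then every element of $\Lambda_z$ is a limit of elements of $\Lambda_{z_k}$. Also $z(\xi)$ lies in the system $\bZ=(Z_l)$, since a dense open subset of $\Lambda_{z(\xi)}$ lies in $\mathcal S$. If $P(\xi)\subseteq P(\eta)$, then $P(\eta)\in\cV_\Sa(\bZ)$ by Theorem \ref{thm:closed}. By Proposition \ref{prop:unique}, $z(\eta)$ lies in some $Z_l$, and so $\eta\in\mathcal S$.

To prove the claim, assume that $\eta\neq0$. Pass to a subsequence along which the maps $\phi$ have the same fibres, each fibre satisfies the same alternative (a) or (b), and the corresponding points converge. Let $y$ be one of the limit points, and let $S$ be the union of the fibres whose points tend to $y$. The pole orders are bounded, so the rational functions $\eta^{(k)}$ converge locally uniformly away from the limit points. By Cauchy's formula, the sum $\eta^{(k)}_S$ of the components near $y$ converges to $\eta_y$. Suppose that $\eta_y\neq0$, with a pole of order $d$. We show that $S$ satisfies (b) or that $d\leq\kappa(S)$.

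Each fibre $S'$ contributes a pole of order at most $2n(S')$, and at most $2n(S')-2$ if it satisfies (a). So $d\leq2n(S)-2$ if some fibre in $S$ satisfies (a). Otherwise $\eta_S^{(k)}\in\mathbb O(S)$, and the points $z(\eta^{(k)}_S)$ converge in $\overline{O(S)}$ to the point defined by $(t-y)^{n(S)}$ and $\eta_y$. If this limit lies in $O(S)$, then $S$ satisfies (b). If not, it is degenerate by Lemma \ref{lem:types}, and again $d\leq2n(S)-2$.

So we may assume that $d\leq2n(S)-2$. Then $n(S)\geq2$, and hence $\sum_Sd_x\geq2$. For each fibre $\{x\}$ in $S$ that satisfies (b) with $o_x=1$, subtract from $\eta_S^{(k)}$ its double pole, whose coefficient $\lambda_x$ is independent of $k$. What remains has a denominator of degree at most $\sum_Sd_x$. The subtracted terms converge to a multiple of $(t-y)^{-2}$. Hence $d\leq\sum_Sd_x$, and therefore $d\leq\kappa(S)$.

It remains to deal with the sets $S$ for which $\eta_y=0$. We add them to the fibre over any point of $\supp\eta$. The enlarged fibre satisfies (a), because $\kappa$ is monotone and $\kappa(S'')\geq o_x+1$ whenever $S''\supsetneq\{x\}$. This proves the claim, and with it the Poisson statement.

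Finally, since $\eta\neq0$, the ideal $Q_\eta$ is not the augmentation ideal. Apply Theorem \ref{thm:main} to the closure of the point $P(\xi)$. It shows that $Q_\xi\subseteq Q_\eta$ if and only if $P(\xi)\subseteq P(\eta')$ for some flip $\eta'$ of $\eta$. Flips only exchange the orders $0$ and $1$, and $\kappa$ never takes the value $1$, so they do not affect (a). By Theorem \ref{thm:main}(3), allowing a flip turns the Poisson form of (b) into the condition $Q_{\xi_x}=Q_{\eta_y}$. This completes the proof.
\end{proof}

\end{document}
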